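\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb,tikz}
\newtheorem{thml}{Theorem}
\newtheorem{claimf}{Claim}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cT}{{\cal T}}

\begin{document}
\title{Asymptotically CAT(0) Cayley Graphs:\\ A Non-Hyperbolic Example}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A metric space is called asymptotically CAT(0) if all its asymptotic cones are CAT(0). The Cayley graphs of a hyperbolic group have this property, because their cones are real trees. We prove that the converse is false: there is a finitely presented, non-hyperbolic group with an asymptotically CAT(0) Cayley graph. In this graph, two geodesics of length $r$ with the same ends stay at distance $o(r)$ from each other. Hence Papasoglu's theorem, that uniformly thin bigons imply hyperbolicity, has no sublinear version, even for Cayley graphs. Our group acts on a CAT(0) $2$-complex in which every flat plane is a substitution tiling of pinwheel type, so that the word metric is asymptotically Euclidean on every flat.
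\end{abstract}

\section{Introduction}

We follow~\cite{BH} for the standard notions of metric geometry. A Cayley graph is always taken with respect to a finite generating set, and all its edges have the same length. An \emph{asymptotic cone} of a metric space $(Y,d)$ is an ultralimit of the spaces $(Y,d/r_n)$, where $r_n\to\infty$, for some base points and some non-principal ultrafilter. A \emph{geodesic bigon} of length $r$ is a pair of geodesics $\gamma,\gamma':[0,r]\to Y$ with the same ends. Its \emph{width} is $\max_t d(\gamma(t),\gamma'(t))$. We study two properties of a Cayley graph $\Gamma$:
\begin{description}
\item[Asymptotic CAT(0) property:] every asymptotic cone of $\Gamma$ is CAT(0);
\item[Sublinear bigon property:] the largest width of a geodesic bigon of length at most $r$ in $\Gamma$ is $o(r)$.
\end{description}
The first property implies the second, since geodesics in a CAT(0) space are unique. Hyperbolic graphs have both. So does the Euclidean plane, but the Cayley graphs of $\mathbb Z^2$ have neither: their cones are normed planes with polygonal unit balls~\cite{Bur}. This leads to the following question. \emph{Is every asymptotically CAT(0) Cayley graph hyperbolic?} To the best of our knowledge, it goes back to Kar's work on this notion~\cite{KarT,Kar}.

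\paragraph{Related work.}
A geodesic space is hyperbolic if and only if all its asymptotic cones are real trees~\cite{Gro}. In particular, sublinearly thin \emph{triangles} imply hyperbolicity. Papasoglu~\cite{Pap} proved that a graph is hyperbolic as soon as its geodesic \emph{bigons} have bounded width. This criterion was developed further in~\cite{CN}, and in~\cite{GP} with bounds on the average width. Kar~\cite{Kar} studied the groups that act geometrically on some asymptotically CAT(0) space, and all colourable hierarchically hyperbolic groups do so~\cite{DMS}. The metrics used in these works are not word metrics.

For graphs without symmetry, the answer to the question is negative. Radin and Sadun~\cite{RS} proved that the edges of the pinwheel tiling~\cite{Rad} approximate Euclidean distances with ratio tending to $1$. Other graphs with this property were constructed in~\cite{BI,Cai}, and unweighted ones in~\cite{PT}. None of them is a Cayley graph.

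To pass to a group, one has to control \emph{all} the flats of a cocompact complex, and the example of $\mathbb Z^2$ suggests that none of them should be periodic. Substitution tilings can be enforced by matching rules~\cite{Moz,GS}, but the complex built from such rules need not be non-positively curved. Kari and Papasoglu~\cite{KP} found aperiodic tile sets for which it is. Even then, the complex has further flats in which a tile is adjacent to a reflected tile, and these flats can be periodic. Martelli~\cite{Mar} recently constructed a non-hyperbolic CAT(0) group without $\mathbb Z^2$ subgroups, using a $4$-dimensional pseudo-Anosov map. We do not use his construction.

\paragraph{Our Contributions.}
We answer the question in the negative.

\begin{thml}[see Theorem~\ref{thm:main} in the paper]
There is a finitely presented group that is not hyperbolic and has an asymptotically CAT(0) Cayley graph.
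\end{thml}

Thus sublinearly thin bigons, unlike sublinearly thin triangles, do not force a group to be hyperbolic (Corollary~\ref{cor:bigon}). The main step is the construction of a complex all of whose flats are of pinwheel type.

\begin{thml}[see Theorems~\ref{thm:cat0} and~\ref{thm:round} in the paper]
There is a finite piecewise Euclidean $2$-complex, with one vertex and with edges of equal length, whose universal cover is CAT(0) and contains flat planes. In each of these planes, any two vertices at distance $r$ are joined by an edge path of length $(1+o(1))r$.
\end{thml}

Section~\ref{sec:prelim} collects the known facts that we use. In Section~\ref{sec:subst} we describe a substitution with an irrational rotation and without acute angles. In Section~\ref{sec:complex} we turn it into a complex. Every tile remembers a fixed number of its ancestors. When it is subdivided, each child forgets one of them, and neighbouring children forget different ones. This keeps the complex finite and non-positively curved, and it excludes the unwanted reflections. We borrow the idea of a tile set that simulates itself from Durand, Romashchenko and Shen~\cite{DRS}, and the use of collared tiles from Anderson and Putnam~\cite{AP}. In Section~\ref{sec:cones} we pass from the flats to the asymptotic cones. Section~\ref{sec:ccl} lists two remaining questions.

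\section{Preliminaries}\label{sec:prelim}

A simply connected piecewise Euclidean $2$-complex with finitely many shapes is CAT(0) if and only if no vertex link contains a cycle of length less than $2\pi$~\cite[II.5.4--5.6]{BH}. In a CAT(0) space, the geodesic $[x,y]$ is unique, local geodesics are geodesics, and the metric is convex. For fixed $z$, the angle $\angle_z(x,y)$ is continuous in $x,y\neq z$. Ultralimits of CAT(0) spaces are CAT(0). For these facts, see~\cite[II.1--II.3]{BH}. A \emph{flat disc} or \emph{flat plane} is an isometrically embedded Euclidean disc or plane. In a proper cocompact space, flat discs with radii tending to infinity subconverge, after translation, to a flat plane.

\begin{lemma}\label{lem:immersion}
Let $X$ be a CAT(0) piecewise Euclidean $2$-complex. Let $P$ be an open convex subset of the plane, cut into polygons, and let $f:P\to X$ map each polygon isometrically into a face. If $f$ is locally injective away from the vertices, then it is an isometric embedding.
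\end{lemma}
\begin{proof}
At each point, $f$ induces a locally injective map from the circle of directions to the link of the image point. This link is a graph with no cycle shorter than $2\pi$, so a locally injective path of length $\pi$ in it is a shortest path. Hence segments are mapped to local geodesics. \qed
\end{proof}

By van Kampen's lemma, every closed edge path in a simply connected $2$-complex $X$ bounds a \emph{reduced disc diagram}. This is a cellular map $D\to X$, where $D$ is a finite contractible planar complex, which is locally injective on each vertex link. If the faces are Euclidean and $\theta(v)$ is the total angle at the vertex $v$ of $D$, then the Gauss--Bonnet formula reads
\begin{equation}\label{eq:gb}
\sum_v\bigl(2\pi-\pi\chi({\rm Lk}\,v)-\theta(v)\bigr)=2\pi .
\end{equation}
See~\cite{MW} for both statements.

\section{A substitution of pinwheel type}\label{sec:subst}

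\subsection{Shapes and Patterns}

Let $\alpha=\arctan(3/4)$, ${\bf u}=(4/5,3/5)$ and ${\bf v}=(3/5,-4/5)$. The number $\alpha/\pi$ is irrational, since $(4+3i)/5$ is not an algebraic integer. The \emph{tilted lattice} $\mathbb Z{\bf u}+\mathbb Z{\bf v}$ contains $(5,0)=4{\bf u}+3{\bf v}$ and $(0,5)=3{\bf u}-4{\bf v}$.

For $k\in\{3,4\}$, the \emph{house} $H_k$ is the pentagon with corners
$$(0,0),\quad 4k{\bf u},\quad (5k,0),\quad (5k,-12),\quad (0,-12).$$
Its \emph{roof} is the triangle spanned by the first three corners. The roof has a right angle at the \emph{apex} $4k{\bf u}$, and its base is called the \emph{eave segment}. The set $\cQ$ of \emph{shapes} consists of $H_3$, $H_4$ and the rectangles
$$12\times12,\qquad 24\times1,\qquad \tfrac13\times\tfrac13,\qquad \tfrac12\times\tfrac13,\qquad \tfrac16\times\tfrac23 .$$
We cut the boundary of each shape into numbered \emph{edges} of length $1/6$. Their ends are the \emph{vertices}, and the \emph{corners} are the vertices with angle less than $\pi$. All angles are at least $\pi/2$.

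A \emph{tiling} is a covering of the plane by tiles with disjoint interiors, such that each tile comes with an isometry onto a shape, and each edge of a tile is an edge of one other tile. At most four tiles contain any vertex. Let $\Delta$ be the largest diameter of a shape. The tiles that meet a given tile form one of finitely many configurations. So there is $\rho>0$ such that, in any tiling, two tiles at distance less than $\rho$ meet. We fix a multiple $\lambda$ of $144$ with $\lambda\ge864$ and $\lambda>3\Delta/\rho$.

For every $Q\in\cQ$ we now cut $\lambda Q$ into \emph{cells}, and we call the result the \emph{pattern} of $Q$; see Fig.~\ref{fig:pattern}. Each cell is identified with a shape by a fixed orientation-preserving isometry.

\smallskip\noindent\emph{Blocks.}
A \emph{block} is a unit square cut into eight cells. In coordinates multiplied by $6$, these are
$$B_1=[0,2]\times[0,2],\quad B_2=[2,5]\times[0,2],\quad B_3=[5,6]\times[0,4],\quad B_4=[3,5]\times[2,4],$$
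and their images $B_1',\dots,B_4'$ under the half-turn about $(3,3)$.

\smallskip\noindent\emph{The frame.}
If $E$ is an edge of $Q$, then the length of $\lambda E$ is a multiple of $24$. We put \emph{marks} on $\lambda E$ at the odd multiples of $12$. Between any two consecutive marks on a side of $\lambda Q$ we place a $24\times1$ cell. In each right-angled corner we place a $12\times12$ cell. If $Q$ is a house, we place a translate of $H_3$ in the left obtuse corner and a translate of $H_4$ in the right one. These also end at marks, because their two sides at that corner have length $12$. All these cells form the \emph{frame}.

\smallskip\noindent\emph{The pattern of $H_k$.}
Cut the eave segment of $\lambda H_k$, from left to right, into $(k\lambda-12)/3$ intervals of length $15$ and three of length $20$. Use them as eave segments of a row of translates of $H_3$ and $H_4$. The first and the last of these houses are the two already in the frame. Two regions remain. The lower one is a union of unit squares of $\mathbb Z^2$, and the upper one is a union of unit squares of the tilted lattice.

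\smallskip\noindent\emph{The pattern of a rectangle.}
Take the two translates of $H_3$ with eave segments $[0,15]\times\{0\}$ and $[15,30]\times\{0\}$, together with their images under the quarter-turns about $(15,15)$. We call these eight houses the \emph{rosette}. The triangle with corners $(0,0)$, $(30,0)$, $24{\bf u}$ consists of two roofs and a $12\times9$ rectangle. Its four rotated copies have disjoint interiors, and they cover $[0,30]^2$ except for a central square of side $6$. So the houses do not overlap, and they enclose a union of unit squares of the tilted lattice. Translate the rosette by an integer vector into $\lambda Q$, away from the frame. The region between the rosette and the frame is a union of unit squares of $\mathbb Z^2$.

\smallskip
In both cases we finish by turning every remaining unit square into a block. This gives two \emph{fields} of blocks, a \emph{straight} one and a \emph{tilted} one. Within a field, the blocks are connected through common sides. Every cell outside the fields borders a field, and every house borders both.

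The following properties are immediate from the construction. Only frame cells meet the boundary of $\lambda Q$, each of them in an arc between two marks. Two frame cells meet only if they are consecutive. For each vertex $V$ of $Q$, the point $\lambda V$ lies in a single cell, the \emph{vertex cell} of $V$. As the marks on $\lambda E$ depend only on $E$, replacing each tile of $\lambda\cT$ by its pattern gives a tiling, for every tiling $\cT$. We call it the \emph{subdivision} of $\cT$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.52]
\foreach \a in {0,180}{\begin{scope}[rotate around={\a:(3,3)}]
\draw (0,0) rectangle (2,2); \draw (2,0) rectangle (5,2);
\draw (5,0) rectangle (6,4); \draw (3,2) rectangle (5,4);
\end{scope}}
\node at (1,1){\scriptsize$B_1$}; \node at (3.5,1){\scriptsize$B_2$};
\node at (5.5,2){\scriptsize$B_3$}; \node at (4,3){\scriptsize$B_4$};
\node at (5,5){\scriptsize$B_1'$}; \node at (2.5,5){\scriptsize$B_2'$};
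\node at (.5,4){\scriptsize$B_3'$}; \node at (2,3){\scriptsize$B_4'$};
\end{tikzpicture}\hfill
\begin{tikzpicture}[scale=.06]
\foreach \a in {0,90,180,270}{\begin{scope}[rotate around={\a:(15,15)}]
\foreach \x in {0,15}{\draw[fill=gray!25] (\x,0)--++(9.6,7.2)--++(5.4,-7.2)--++(0,-12)--++(-15,0)--cycle;}
\end{scope}}
\end{tikzpicture}\hfill
\begin{tikzpicture}[scale=.035]
\draw (0,0)--(67.2,50.4)--(105,0)--(105,-45)--(0,-45)--cycle;
\foreach \x in {0,15,30}{\draw[fill=gray!25] (\x,0)--++(9.6,7.2)--++(5.4,-7.2)--++(0,-12)--++(-15,0)--cycle;}
\foreach \x in {45,65,85}{\draw[fill=gray!25] (\x,0)--++(12.8,9.6)--++(7.2,-9.6)--++(0,-12)--++(-20,0)--cycle;}
\draw (0,-45) rectangle (12,-33); \draw (93,-45) rectangle (105,-33);
\draw (57.6,43.2)--(64.8,33.6)--(74.4,40.8);
\end{tikzpicture}
\caption{A block, the rosette, and a sketch of the pattern of a house (not to scale, and without the blocks and the $24\times1$ cells).}
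\label{fig:pattern}
\end{figure}

\subsection{Rigidity}

The next lemma is the reason for the form of the blocks. It will be used to exclude reflections.

\begin{lemma}\label{lem:rigid}
Let $C$ be a convex polygon that is a union of cells of the pattern of $Q$. Suppose that each side of $C$ lies in the boundary of $\lambda Q$, or in a single cell that does not belong to $C$. Then $C=\lambda Q$.
\end{lemma}
\begin{proof}
We use two rules.
\begin{itemize}
\item[(a)] Suppose that cells of $C$ border a segment along its whole length, and that at least two cells border it from the other side. Then all the latter belong to $C$. Indeed, the segment would otherwise lie in a side of $C$ that violates the hypothesis.
\item[(b)] If $C$ covers the three other quadrants at a right-angled corner of a cell, then this cell belongs to $C$, by convexity.
\end{itemize}
Inside a block, rule (a) gives the implications
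$$B_1\Rightarrow B_3',B_4',\qquad B_2\Rightarrow B_4,B_4',\qquad B_3\Rightarrow B_2,B_4,\qquad B_4\Rightarrow B_1',B_2',$$
and those with primed and unprimed cells exchanged. They lead from any cell to any other. So $C$ contains every block of which it contains a cell. Each side of a block is bordered by at least two of its cells. Therefore, by (a), if $C$ contains a cell of a field or a cell bordering a field, then it contains the whole field. In particular, $C$ contains a field.

The tilted field covers three quadrants at the apex of some house: take the second house of the row, or the apex $12{\bf u}$ in the rosette. So if $C$ contains the tilted field, then by (b) it contains a house, and hence the straight field. Thus $C$ contains the straight field in any case. It follows that $C$ contains all the houses, by convexity if $Q$ is a rectangle, and by (a) applied to the top side of the field if $Q$ is a house. Hence $C$ contains both fields. Finally, (a) gives each row of $24\times1$ cells, and (b) gives the $12\times12$ cells. \qed
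\end{proof}

\section{A CAT(0) complex with hierarchical flats}\label{sec:complex}

\subsection{Using Bounded Memory}

Let $T_0$ be the grid of $12\times12$ squares, and let $T_{n+1}$ be the subdivision of $T_n$. The cells of $\lambda F$ are the \emph{children} of the tile $F$. An edge $e$ of $T_{n+1}$ is \emph{old} if it lies on $\lambda E$ for some edge $E$ of $T_n$, its \emph{parent}. All other edges, including those of $T_0$, are \emph{new}. We set $\beta(e)=n$ for a new edge of $T_n$, and $\beta(e)=\beta(E)$ for an old edge with parent $E$.

We direct all edges. This is done arbitrarily in $T_0$, and once and for all in the interior of each pattern. Old edges take the direction of their parent. We also choose a reference ray along one of the edges at each vertex. Again, this is done arbitrarily in $T_0$, and once and for all at the interior vertices of each pattern. A vertex $\lambda V$ keeps the ray of $V$, and a vertex interior to $\lambda E$ takes the direction of $E$. The \emph{bearing} of an end of an edge is the counterclockwise angle from the reference ray to the edge. It takes finitely many values.

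Fix an integer $m$ that exceeds the number of cells of every pattern by at least $12$. We assign to each tile $f$ of $T_n$ a set $M(f)$ of integers, the \emph{generations} that it remembers. For an edge $e$ between $f$ and $g$, we write $M(e)=M(f)\cap M(g)$. These sets will satisfy:
\begin{itemize}
\item[(M1)] $M(f)$ has $m+1$ elements, and its two largest are $n$ and $n-1$;
\item[(M2)] $M(e)$ has $m$ elements, and it contains $\beta(e)-1$;
\item[(M3)] if $e,e'$ are the edges at a corner of $f$, then $M(e)\cup M(e')=M(f)$.
\end{itemize}
For the square of $T_0$ with grid coordinates $(i,j)$, take
$$M=\{0,-1,\dots,2-m\}\cup\{-m-(i\bmod2),\ -m-2-(j\bmod2)\}.$$
The three conditions hold. Assume that they hold in $T_n$. For an edge $E$ let $D(E)=M(E)\setminus\{n,\beta(E)-1\}$, and for a vertex $V$ let $D(V)$ be the intersection of the sets $D(E)$ over the edges at $V$. At most four tiles surround $V$, so $|D(V)|\ge m-7$. Each child $f$ of a tile $F$ \emph{forgets} a generation $\varphi(f)\in M(F)\setminus\{n\}$, chosen as follows.
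\begin{itemize}
\item The vertex cell of $V$ forgets $\min D(V)$.
\item The other frame cells along $\lambda E$ are treated in the direction of $E$. Each forgets the least element of $D(E)$ not yet used along $\lambda E$.
\item The remaining cells are treated in a fixed order. The first one, called \emph{central}, is chosen disjoint from the frame. Each forgets the least element of $M(F)\setminus\{n\}$ not yet used by a cell that it meets.
\end{itemize}
Set $M(f)=(M(F)\setminus\{\varphi(f)\})\cup\{n+1\}$. By construction:
\begin{itemize}
\item[(F1)] two children of $F$ that meet forget different generations;
\item[(F2)] the two tiles at an old edge with parent $E$ forget the same generation, and it belongs to $D(E)$.
\end{itemize}

\begin{lemma}
Conditions (M1)--(M3) hold in $T_{n+1}$.
\end{lemma}
\begin{proof}
Condition (M1) is clear. For an edge $e$ between $f$ and $g$, (F1) and (F2) give
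\begin{equation}\label{eq:M}
M(e)=\{n+1\}\cup\begin{cases}M(F)\setminus\{\varphi(f),\varphi(g)\}&\text{if $e$ is new, inside $\lambda F$,}\\ M(E)\setminus\{\varphi(f)\}&\text{if $e$ is old, with parent $E$.}\end{cases}
\end{equation}
This implies (M2). For (M3), it now suffices to show that $M(e)\ne M(e')$. If both edges are new, then the two neighbours across them are distinct by convexity, and they meet, so (F1) applies. If $e$ is old with parent $E$ and $e'$ is new, then the corner is a mark. The neighbour $g$ across $e'$ is the next frame cell along $\lambda E$, so $\varphi(g)\in M(e)\setminus M(e')$. If both edges are old, then their parents meet at a corner of $F$, and we use (F2) and (M3) for $F$. \qed
\end{proof}

We now keep only a finite amount of this information. Let $i_0>i_1>\dots>i_m$ be the elements of $M(f)$. We call the indices $0,\dots,m$ \emph{slots}. The \emph{marking} of $f$ consists of the following data.
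\begin{enumerate}
\item The shape of $f$ and, if $f$ has a parent, its \emph{position}: the shape of the parent, and the cell that $f$ occupies in the pattern.
\item The direction and the two bearings of each edge. For an old edge $e$ with parent $E$, also two \emph{indices} $(j,k)$: the edge $e$ is the $j$-th one along $\lambda E$, and $\varphi(f)$ is the $k$-th largest element of $M(E)$.
\item The set of \emph{linked} slots, that is, of those $a$ with $i_{a+1}=i_a-1$.
\item For each edge $e$ and each slot $a$, an \emph{instruction}. It is \emph{skip} if $i_a\notin M(e)$. It is \emph{copy} if $i_a\in M(e)$ and $i_a<\beta(e)$. Otherwise $e$ descends from an edge of the ancestor of $f$ in $T_{i_a}$, and the instruction is $(r,\nu)$, where $r$ is the number of that edge and $\nu\in\{\text{new},\text{old}\}$ is its status.
\end{enumerate}
There are finitely many markings. Slot $0$ is always linked and never skipped. By (M2), we have:
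\begin{itemize}
\item[(M4)] if an edge has the instruction $(r,\text{new})$ at slot $a$, then $a$ is linked, and this edge has the instruction \emph{copy} at slot $a+1$.
\end{itemize}

The markings of the children of $F$ are determined by the marked tiles that meet $F$. Indeed, the choice of $\varphi$ only uses the relative order of the generations. The skipped slots show how the slots of two adjacent tiles correspond, and $\beta(E)-1$ is the first copied slot of $E$. Once the forgotten slots are known, the new markings are read off from~\eqref{eq:M}.

The \emph{cluster} of $f$ is the set of tiles reached from $f$ by repeatedly crossing old edges. It consists of $f$ alone, or of two $24\times1$ cells, or of the vertex cells around one point. Call it a \emph{step} to pass from a tile to a tile that meets it. Let $\Omega(f)$ be the patch of marked tiles within two steps of the cluster. The \emph{state} of $f$ is this patch with $f$ distinguished, up to orientation-preserving isometry. There are finitely many states.

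\begin{lemma}\label{lem:state}
The state $s$ of $F$ and a cell $p$ of its pattern determine the state $\sigma(s,p)$ of the child $f$ at $p$. They also determine the slot $\psi(s,p)\in\{1,\dots,m\}$ of $F$ that $f$ forgets.
\end{lemma}
\begin{proof}
The patch $\Omega(f)$ lies within distance $3\Delta<\lambda\rho$ of $f$. So it consists of children of tiles that meet $F$. Their markings and their forgotten slots are determined by the marked tiles within two steps of $F$, which belong to $\Omega(F)$. \qed
\end{proof}

Let $S$ be the set of states that occur in infinitely many $T_n$. It is closed under $\sigma$, and it contains all the states of $T_n$ for every $n\ge n_0$, for some $n_0\ge1$. When we speak of the shape, the edges or the marking of a state, we refer to its distinguished tile.

Let $s\in S$, and let $r$ be the number of one of its edges. We define a \emph{symbol} $\langle s,r\rangle$. If the edge is old, the symbol is the patch $\Omega$ with this edge distinguished instead of the tile. If the edge is new, the symbol consists of the shape of the parent, the place of the edge in the pattern, and its two bearings. In $T_n$, $n\ge n_0$, the two tiles at an edge give it the same symbol, because they have the same cluster or the same parent. The symbol determines the status and the bearings of the edge, and its indices if it is old. Moreover:
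\begin{itemize}
\item[(R)] If the edge is old, then $s$ and $r$ are determined by $\langle s,r\rangle$ and the side (left or right) of the edge on which $s$ lies. If it is new, they are determined by these data and any state $s'$ such that $s=\sigma(s',p)$ for some $p$.
\end{itemize}
In the second case, $p$ is the position of $s$, which is the cell on the given side of the edge.

\subsection{Using Words}

A \emph{word} is a tuple $x=(x_0,\dots,x_m)\in S^{m+1}$. Its shape, edges and marking are those of $x_0$. It is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] For every linked slot $a$, we have $x_a=\sigma(x_{a+1},p)$ for some cell $p$.
\item[(A2)] If an edge $e$ has the instruction $(r,\nu)$ at slot $a$, then $x_a$ has an edge numbered $r$, of status $\nu$, and it lies on the same side of this edge as $x_0$ lies of $e$.
\end{itemize}
The \emph{label} of an edge of an admissible word is a list with one entry for each slot $a$ that is not skipped, in increasing order of $a$. The entry is $x_a$ if the instruction is \emph{copy}, and $\langle x_a,r\rangle$ if it is $(r,\nu)$. The first entry is the symbol of the edge itself.

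Let $K$ be the following finite complex. It has one vertex, and one directed loop of length $1/6$ for each label. It has one face for each admissible word. The face is a copy of the shape, and each of its edges is glued to the loop with the same label, respecting directions. Let $G=\pi_1(K)$, and let $X$ be the universal cover of $K$. The $1$-skeleton $\Gamma$ of $X$ is the Cayley graph of $G$ with respect to the loops of $K$.

\begin{theorem}\label{thm:cat0}
The complex $X$ is CAT(0), and it contains a flat plane.
\end{theorem}
\begin{proof}
The nodes of the link of $K$ are the ends of the loops, and each has a bearing. The arcs of the link are the angles of the faces, and their lengths lie in $[\pi/2,\pi]$. Traversing an arc counterclockwise increases the bearing by its length, modulo $2\pi$.

Suppose that the link has a cycle shorter than $2\pi$. It has at most three arcs, and the signed sum of their lengths is zero. This is impossible for one arc. For three arcs, one length would be the sum of the other two, and the total would be at least $2\pi$. So there are two arcs, of equal length less than $\pi$, traversed in opposite senses. They are corners of two admissible words $x$ and $y$. At these corners, corresponding edges have the same label, and the two faces lie on the same side of them.

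Apply (R) to the first entry of one of these labels. If the edge is new, use also the second entry, which is $x_1=y_1$, and (A1). We get that $x_0=y_0$, and that the two corners are the same corner of this state. In particular, $x$ and $y$ have the same instructions. Let $a$ be any slot. By (M3), one of the two edges at the corner does not skip $a$. If its instruction is \emph{copy}, then $x_a=y_a$. If it is $(r,\text{old})$, then $x_a=y_a$ by (A2) and (R). If it is $(r,\text{new})$, then $x_{a+1}=y_{a+1}$ by (M4), and $x_a=y_a$ by (A1), (A2) and (R). Hence $x=y$ and the two arcs coincide, a contradiction. So $X$ is CAT(0).

A central child forgets the least generation of its parent. Start from a tile of $T_{n_0}$ and pass $m$ times to the central child. We reach a tile $F$ with $M(F)=\{n_0,\dots,n_0+m\}$. Every descendant $f$ of $F$ remembers only generations at least $n_0$. Give it the word whose $a$-th letter is the state of its ancestor in $T_{i_a}$. This word is admissible, by the definition of the marking.

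Let two descendants of $F$ share an edge $e$, and let $i\in M(e)$. If $i<\beta(e)$, they have the same ancestor in $T_i$. Otherwise, their ancestors are the two tiles at the ancestor of $e$, and these give it the same symbol. So the two labels of $e$ agree. Hence, for each $h$, the words define a map $\lambda^hF\to K$, which lifts to $X$. Adjacent tiles lie on different sides of their common directed edge, so Lemma~\ref{lem:immersion} applies. Thus $X$ contains arbitrarily large flat discs, and so a flat plane. \qed
\end{proof}

For a word $x$ and a cell $p$ of its pattern, let $x^p$ be the word obtained from $x$ by deleting the letter in slot $\psi(x_0,p)$ and putting $\sigma(x_0,p)$ in front. Since slot $0$ is linked, every admissible word $y$ has the form $x^p$. Here $p$ is the position of $y$, $x_0=y_1$, and $x$ is determined by $y$ except in slot $\psi(x_0,p)$.

\begin{lemma}\label{lem:children}
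Let $x$ be a word.
\begin{enumerate}
\item If $x^p$ is admissible, then the label of its new edge between the cells $p$ and $q$ is the symbol of that edge, followed by $x$ without the slots $\psi(x_0,p)$ and $\psi(x_0,q)$.
\item The word $x$ is admissible if and only if all the words $x^p$ are.
\item If $x$ is admissible, then the label of an old edge of $x^p$, with parent $E$ and indices $(j,k)$, is the symbol of that edge, followed by the label of $E$ in $x$ without its $k$-th entry.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a tile $F$ with state $x_0$ in some $T_n$, and compare its marking with those of its children. Statements 1 and 3 restate~\eqref{eq:M}. The conditions on slot $0$ of $x^p$ hold automatically. The other conditions on $x^p$ are exactly the conditions on $x$ that do not involve slot $\psi(x_0,p)$ and, in the case of (A2), concern an edge $E$ such that $p$ borders $\lambda E$. So the children of an admissible word are admissible.

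Conversely, a condition (A1) involves two slots. By (F1), among three cells with a common point, one keeps both slots. A condition (A2) involves one slot and one edge $E$. Of two consecutive frame cells along $\lambda E$, one keeps this slot. So every condition on $x$ is a condition on some $x^p$. \qed
\end{proof}

\subsection{The Flats of $X$}

A \emph{$K$-tiling} is a tiling with an admissible word of the right shape on each tile, such that the two tiles at each edge give it the same label and the same direction. Tiles may be reflected copies of their shapes. Two adjacent tiles \emph{cancel} if they carry the same word and their common edge has the same number in both. A $K$-tiling is \emph{reduced} if no two tiles cancel.

By invariance of domain, a flat plane in $X$ contains every open face that it meets, so it is a union of faces. Distinct faces of $X$ at an edge do not cancel, since $X\to K$ is a covering. Hence every flat plane is a reduced $K$-tiling.

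\begin{theorem}\label{thm:hier}
Every reduced $K$-tiling $\cT$ is, as a tiling, the subdivision of a reduced $K$-tiling.
\end{theorem}
\begin{proof}
Write the word of a tile $t$ as $x(t)^{p(t)}$. The word $x(t)$ is defined in all slots but one, and $p(t)$ is a cell in the pattern of a shape $Q$. We get a \emph{chart}, the isometry from $t$ onto $p(t)\subset\lambda Q$.

The two tiles $t,t'$ at an edge agree on its status. Suppose that the edge is new. By Lemma~\ref{lem:children}(1), we have $x(t)_0=x(t')_0$, and we abbreviate $\psi(x(t)_0,\cdot)$ to $\psi(\cdot)$. The two charts agree on the edge, and they send it to an edge between two cells $p=p(t)$ and $q$. There are two cases. If $p(t')=q$, then the charts combine to an isometry on $t\cup t'$. If $p(t')=p$, then $t'$ is the mirror image of $t$, and we call the edge a \emph{fold}. In both cases,
\begin{equation}\label{eq:agree}
x(t)\text{ and }x(t')\text{ agree outside the slots }\psi(p)\text{ and }\psi(q).
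\end{equation}
The folds and the old edges are called \emph{walls}.

\begin{claimf}\label{cl:convex}
At a vertex on a wall, each sector between consecutive walls has angle at most $\pi$. If a chart sends the vertex to an interior point of $\lambda Q$, then the walls at it are two opposite folds or four folds.
\end{claimf}
The charts of the tiles in a sector combine to a local isometry into $\lambda Q$. If they send the vertex to the boundary, the angle is at most $\pi$ by convexity. Otherwise all the edges at the vertex are new. The charts then map the circle of directions at the vertex to the circle of directions at its image, with unit speed, reversing the sense at each fold. The number of folds is even and positive. So the total rotation is less than $2\pi$ in absolute value, and hence is zero. Thus two folds must be opposite, and four folds form four right angles. \hfill$\diamond$

\smallskip
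By Claim~\ref{cl:convex}, the components of the complement of the walls are convex. We call their closures \emph{chambers}. The charts of a chamber combine to an isometry onto a convex union $C$ of cells of one pattern.

\begin{claimf}\label{cl:full}
For every chamber, $C=\lambda Q$.
\end{claimf}
Suppose not. By Lemma~\ref{lem:rigid}, some side of $C$ has consecutive edges $e_1,e_2$ that are bordered from outside by distinct cells $q_1,q_2$. Their common vertex is interior to $\lambda Q$. Let $t_1,t_2$ be the tiles of the chamber at the corresponding edges of $\cT$ (possibly $t_1=t_2$), and let $p_i=p(t_i)$. These two edges are folds. Let $t_1',t_2'$ be the tiles across them. No wall enters the chamber, so by Claim~\ref{cl:convex} there is no other wall at the common vertex. Hence either $t_1=t_2$ and $t_1'=t_2'$, or each of these pairs shares a new edge that lies over the edge between $p_1$ and $p_2$.

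By (F1), the slot $a=\psi(q_1)$ differs from $\psi(p_1)$, $\psi(p_2)$ and $\psi(q_2)$. Going around the vertex and using~\eqref{eq:agree}, we get
$$x(t_1)_a=x(t_2)_a=x(t_2')_a=x(t_1')_a .$$
By~\eqref{eq:agree} for the fold between $t_1$ and $t_1'$, the words $x(t_1)$ and $x(t_1')$ also agree in all other slots in which they are defined. So $t_1$ and $t_1'$ cancel, a contradiction. \hfill$\diamond$

\begin{claimf}
For every chamber there is an admissible word $x$ such that its tile at each cell $p$ carries $x^p$.
\end{claimf}
Fix a slot $a$. By (F1), the cells $p$ with $\psi(p)=a$ are pairwise disjoint convex polygons. Each of them avoids the boundary of $\lambda Q$ or meets it in an arc. So their complement in $\lambda Q$ is connected, and the other cells are connected through common edges. By~\eqref{eq:agree}, these other cells all give the same letter in slot $a$. This defines $x$, which is admissible by Lemma~\ref{lem:children}(2). \hfill$\diamond$

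\smallskip
Let two chambers, with words $x$ and $y$, share an edge. It is old, and both chambers give it the same direction and the same index $j$. So they share the whole scaled parent edge, say $\lambda E$, and they direct it in the same way. Hence the chambers, scaled by $1/\lambda$, form a tiling. At each edge along $\lambda E$, the two chambers also agree on the index $k$. By Lemma~\ref{lem:children}(3), the labels of $E$ in $x$ and in $y$ agree outside the $k$-th entry. Consecutive frame cells have different values of $k$, so these labels are equal. We have obtained a $K$-tiling. It is reduced, for if two chambers cancelled, then so would their tiles along $\lambda E$. \qed
\end{proof}

Every pattern contains a rectangle. The pattern of a rectangle contains rectangles parallel to it, and rectangles rotated by $\alpha$. So the $h$-fold subdivision of any tile contains rectangles in $h$ directions that form an arithmetic progression with difference $\alpha$. As $\alpha/\pi$ is irrational, these directions become dense. The next proof adapts the argument of Radin and Sadun~\cite{RS}. We write $d_\cT$ for the length of a shortest edge path in $\cT$, and $|yz|$ for the Euclidean distance.

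\begin{theorem}\label{thm:round}
For every $\eta>0$ there is $r_0$ such that $d_\cT(y,z)\le(1+\eta)|yz|$ for every reduced $K$-tiling $\cT$ and all its vertices $y,z$ with $|yz|\ge r_0$.
\end{theorem}
\begin{proof}
Let $c$ be the limit, as $r\to\infty$, of the supremum of $d_\cT(y,z)/|yz|$ over all such $\cT$ and all vertices with $|yz|\ge r$. It is finite, since one can follow the boundaries of the tiles that meet the segment $yz$. Suppose that $c>1$, and choose $\theta\in(0,\pi/2)$ with $c\cos\theta>1$. Choose $h$ such that the $h$-fold subdivision of any tile contains an edge within angle $\theta$ of any given direction. Put $B=\Delta\lambda^h$, and choose $N\ge4B$ such that
$$\kappa:=c\,(\cos\theta-24B^2/N)-1>0 .$$

Let $r=|yz|$ be large, and define $k$ by $N\lambda^k\le r<N\lambda^{k+1}$. Apply Theorem~\ref{thm:hier} $k+h$ times, and consider the resulting large tile that contains the midpoint of $yz$. Its $h$-fold subdivision has an edge $ab$, of length $\ell=\lambda^k/6$, whose direction is within $\theta$ of that of $yz$. The segment $ab$ is a straight edge path of $\cT$, and its ends lie within $B\lambda^k\le r/4$ of the midpoint.

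The projections of $ya$ and $bz$ to the line $yz$ have length at least $r/4$ each, and at most $r-\ell\cos\theta$ together. Their perpendicular components are at most $B\lambda^k$. Hence
$$|ya|+|bz|\le r-\ell\cos\theta+4B^2\lambda^{2k}/r\le r-\ell\,(\cos\theta-24B^2/N).$$
It follows that, uniformly as $r\to\infty$,
$$d_\cT(y,z)\le(c+o(1))(|ya|+|bz|)+\ell\le cr-\kappa\ell+o(r)\le\Bigl(c-\frac{\kappa}{6N\lambda}+o(1)\Bigr)r .$$
This contradicts the definition of $c$. \qed
\end{proof}

\section{The asymptotic cones of $\Gamma$}\label{sec:cones}

Let $d$ be the CAT(0) metric of $X$, and let $d_\Gamma$ be the path metric of $\Gamma$. We extend $d_\Gamma$ to a $G$-invariant pseudometric on $X$, by replacing each point with a vertex of the smallest cell containing it, chosen equivariantly. The action of $G$ is proper and cocompact, so there is a constant $L$ with
$$d-2\Delta\le d_\Gamma\le Ld+L .$$
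Fix an ultrafilter $\omega$, base points, and scales $r_n\to\infty$. The corresponding cones of $X$ and of $\Gamma$ are one set $X_\omega$ with two geodesic metrics $d\le d_\Gamma\le Ld$. The metric $d$ is CAT(0). Segments $[x,y]$ and angles always refer to $d$.

\subsection{Intermediate Results}

\begin{lemma}\label{lem:local}
For every $\eta>0$ there are $R\ge\ell>0$ with the following property. If $y$ is the centre of a flat disc of radius $R$ in $X$, and $z$ is a point of this disc with $d(y,z)\le\ell$, then $d_\Gamma(y,z)\le(1+\eta)\ell$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:round}, we can choose $\ell$ so large that $d_\Gamma(y,z)\le(1+\eta)\ell-4L$ whenever $y,z$ lie in a flat plane and $d(y,z)\le\ell$. Suppose that no $R$ works, and take counterexamples $y_n,z_n$ with radii tending to infinity. After translating and passing to a subsequence, the discs converge to a flat plane, and $y_n,z_n$ converge to points $y,z$ of it. For large $n$ we get $d_\Gamma(y_n,z_n)\le d_\Gamma(y,z)+4L\le(1+\eta)\ell$, a contradiction. \qed
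\end{proof}

\begin{lemma}\label{lem:triangle}
Let $x,y,z\in X_\omega$, and let $[a,b]$ be a subsegment of $[y,z]$ that is disjoint from $[x,y]\cup[x,z]$. Then $d_\Gamma(a,b)=d(a,b)$.
\end{lemma}
\begin{proof}
Write the triangle $xyz$ as an ultralimit of geodesic triangles of $X$. For each $n$, subdivide finitely many cells of $X$ so that the $n$-th triangle is an edge path. Fill it with a reduced disc diagram $f_n:D_n\to X$, and give $D_n$ the induced piecewise Euclidean metric. The total angle at an interior vertex is the length of an immersed closed path in a link of $X$, so it is at least $2\pi$. Thus $D_n$ is CAT(0). The map $f_n$ is $1$-Lipschitz, and hence the three sides of $\partial D_n$ are geodesics of $D_n$. Call an interior vertex \emph{singular} if its angle exceeds $2\pi$.

\begin{claimf}
The number of singular vertices is at most a constant $N_0$ independent of $n$.
\end{claimf}
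In~\eqref{eq:gb}, each of the three vertices of the triangle contributes at most $\pi$. Any other boundary vertex contributes at most $0$: either its link is disconnected, or its angle is at least $\pi$ because the sides are geodesics. So the excesses $\theta(v)-2\pi$ of the singular vertices sum to at most $\pi$. Each such $\theta(v)$ is a sum of angles of shapes, or a multiple of $\pi$. These values form a discrete set, so the excesses are bounded away from zero. \hfill$\diamond$

\smallskip
Let $D_\omega$ be the ultralimit of the diagrams, scaled by $1/r_n$ and based at a vertex of the triangle. It is CAT(0), and it has a $1$-Lipschitz map $f$ to $X_\omega$. We use the same letters for the boundary points of $D_\omega$ as for their images. In $D_\omega$, too, $[a,b]$ is disjoint from $[x,y]\cup[x,z]$.

For $w\in[a,b]$, the geodesic $[x,w]$ of $D_\omega$ meets $[y,z]$ only in $w$. Indeed, the two would otherwise share a nontrivial segment ending at $w$. Continuing $[x,w]$ along $[y,z]$ would then give a local geodesic, hence a geodesic, from $x$ through $w$ to $y$ or to $z$. This contradicts the disjointness.

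Parametrize $[a,b]$ by arc length as $w(t)$, $0\le t\le d(a,b)$. For $0<s<1$, let $w_s(t)$ be the point of $[x,w(t)]$ at distance $s\,d(x,w(t))$ from $w(t)$. By convexity, $w_s$ is $1$-Lipschitz. It avoids $[y,z]$, and for small $s$ it also avoids the other two sides. Fix such an $s$. By compactness, $w_s$ is at positive distance from the triangle. It is the ultralimit of $1$-Lipschitz paths $w_{s,n}:[0,l_n]\to D_n$, defined in the same way, where $\lim_\omega l_n/r_n=d(a,b)$.

Fix $\eta>0$, and take $R$ and $\ell$ from Lemma~\ref{lem:local}. For $\omega$-almost all $n$, the path $w_{s,n}$ stays at distance more than $R$ from $\partial D_n$. Sample it at the parameters $0,\ell,2\ell,\dots$ and $l_n$. We move through the samples in order, and we bound the $d_\Gamma$-distance between their images.
\begin{itemize}
\item Suppose that the current sample is at distance more than $R$ from all singular vertices. Its $R$-ball in the CAT(0) space $D_n$ is locally Euclidean, so it is a Euclidean disc. By Lemma~\ref{lem:immersion}, $f_n$ embeds this disc isometrically. We move to the next sample, at a cost of at most $(1+\eta)\ell$.
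\item Suppose that it is within $R$ of a singular vertex. We jump just past the last sample within $R$ of that vertex, or to the end of the path if this sample is the final one. The cost is at most $L(2R+\ell)+L$, and this happens at most $N_0$ times.
\end{itemize}
The total cost is at most $(1+\eta)l_n+O(1)$, where the constant does not depend on $n$. So the images under $f$ of the ends of $w_s$ are at $d_\Gamma$-distance at most $(1+\eta)d(a,b)$. Letting $\eta\to0$ and then $s\to0$ gives $d_\Gamma(a,b)\le d(a,b)$. \qed
\end{proof}

For $x,y\in X_\omega$, let $U(x,y)$ be the set of points $z\in[x,y]$ that are avoided by some path from $x$ to $y$. It is an open subset of the interior of $[x,y]$.

\begin{lemma}\label{lem:cut}
If $a,b$ are the ends of a component of $U(x,y)$, then $d_\Gamma(a,b)=d(a,b)$.
\end{lemma}
\begin{proof}
Let $z\in U(x,y)$. Along a path from $x$ to $y$ that avoids $z$, the angle $\angle_z(x,\cdot)$ varies continuously from $0$ to $\pi$. So there is a point $w$ with $\angle_z(x,w)=\pi/2$. Then $[w,z]$ meets $[x,z]$ only in $z$, and $z\notin[w,x]$. Hence Lemma~\ref{lem:triangle}, for the triangle $wxz$, applies to all subsegments of $[x,z]\setminus\{z\}$ close enough to $z$. By continuity, $d_\Gamma=d$ on a neighbourhood of $z$ in $[x,z]$. By symmetry, the same holds in $[z,y]$. Compactness and the triangle inequality now give $d_\Gamma\le d$ on each compact subsegment of the component. The lemma follows by continuity. \qed
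\end{proof}

\subsection{The CAT(0) Inequality}

The last step is in the spirit of the theory of tree-graded spaces~\cite{DS}; see also~\cite[Theorem~D]{Kar}.

\begin{theorem}\label{thm:main}
The finitely presented group $G$ is not hyperbolic, and every asymptotic cone of its Cayley graph $\Gamma$ is CAT(0).
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:cat0}, $X$ contains a flat plane. So $X$ is not hyperbolic, and neither is the quasi-isometric graph $\Gamma$.

We first show that every $d_\Gamma$-geodesic $\gamma$ from $x$ to $y$ in $X_\omega$ has image $[x,y]$. Like every path from $x$ to $y$, it contains $[x,y]\setminus U(x,y)$. Let $a,b$ be the ends of a component of $U(x,y)$. By Lemma~\ref{lem:cut}, the part of $\gamma$ between $a$ and $b$ has $d$-length at most $d_\Gamma(a,b)=d(a,b)$, so it is $[a,b]$. Hence the arc $\gamma$ contains the arc $[x,y]$. As they have the same ends, they are equal.

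Now consider a geodesic triangle $xyz$ for $d_\Gamma$. Its sides are $[x,y]$, $[y,z]$ and $[z,x]$. Geodesics are unique, so the triangle consists of three segments $[x,x']$, $[y,y']$, $[z,z']$ and a triangle $x'y'z'$, which is a point or a simple closed curve. Let $a,b$ be distinct points of this curve. Every interior point of $[a,b]$ is avoided by one of the two arcs between $a$ and $b$. So $d_\Gamma(a,b)=d(a,b)$, by Lemma~\ref{lem:cut}. Therefore the triangle $x'y'z'$ satisfies the CAT(0) inequality for $d_\Gamma$.

Take its filled Euclidean comparison triangle, and attach to the three corners segments of lengths $d_\Gamma(x,x')$, $d_\Gamma(y,y')$ and $d_\Gamma(z,z')$. The resulting space is CAT(0). Its three free ends span a geodesic triangle, which maps onto $xyz$. This map is an isometry on each side, and it does not increase distances. Hence $xyz$ satisfies the CAT(0) inequality. \qed
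\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:bigon}
The non-hyperbolic Cayley graph $\Gamma$ has the sublinear bigon property.
\end{corollary}
\begin{proof}
Otherwise there are $\varepsilon>0$ and bigons of length at most $r_n$ and width at least $\varepsilon r_n$, where $r_n\to\infty$. In the cone with scales $r_n$, based at their initial points, they give two distinct geodesics with the same ends. This contradicts Theorem~\ref{thm:main}. \qed
\end{proof}

The construction also rules out periodic flats, a phenomenon first exhibited, in dimension four, in~\cite{Mar}.

\begin{corollary}
Every asymptotic cone of $\Gamma$ contains an isometric copy of the Euclidean plane, but $G$ has no subgroup isomorphic to $\mathbb Z^2$.
\end{corollary}
\begin{proof}
Every vertex of $\Gamma$ lies in a flat plane of $X$, by Theorem~\ref{thm:cat0} and vertex-transitivity. So the first statement follows from Theorem~\ref{thm:round}. By the flat torus theorem~\cite[II.7.1]{BH}, a subgroup $\mathbb Z^2$ would act cocompactly by translations on a flat plane of $X$. The edges of this plane would have finitely many directions. However, by Theorem~\ref{thm:hier}, it contains $h$-fold subdivisions of tiles for every $h$, and so it has edges in infinitely many directions. \qed
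\end{proof}

\section{Conclusion}\label{sec:ccl}

We have shown that a word metric can be asymptotically CAT(0) without being hyperbolic. Our proof concerns one generating set, since it uses that every generator is a straight segment of $X$ and that all of them have the same length. We do not know whether there is a non-hyperbolic group \emph{all} of whose Cayley graphs are asymptotically CAT(0).

Our argument also gives no rate for the width of the bigons of $\Gamma$. This width is $o(r)$ by Corollary~\ref{cor:bigon}, and it is unbounded by~\cite{Pap}. We leave open how slowly it can grow in a non-hyperbolic Cayley graph.

\begin{thebibliography}{99}
\bibitem{AP} J.E. Anderson, I.F. Putnam. Topological invariants for substitution tilings and their associated $C^*$-algebras. \emph{Ergodic Theory Dynam. Systems} 18 (1998).
\bibitem{BH} M.R. Bridson, A. Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.
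\bibitem{Bur} D. Burago. Periodic metrics. \emph{Adv. Soviet Math.} 9 (1992).
\bibitem{BI} D. Burago, S. Ivanov. Uniform approximation of metrics by graphs. arXiv:1210.2435.
\bibitem{Cai} Z. Cai, K. Chen, S. Du, A. Filtser, S. Pettie, D. Skora. The squishy grid problem. arXiv:2507.23105.
\bibitem{CN} I. Chatterji, G.A. Niblo. A characterization of hyperbolic spaces. \emph{Groups Geom. Dyn.} 1 (2007).
\bibitem{DS} C. Dru\c{t}u, M. Sapir. Tree-graded spaces and asymptotic cones of groups. \emph{Topology} 44 (2005).
\bibitem{DRS} B. Durand, A. Romashchenko, A. Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78 (2012).
\bibitem{DMS} M.G. Durham, Y. Minsky, A. Sisto. Asymptotically CAT(0) spaces, Z-structures, and the Farrell--Jones conjecture. Preprint, 2025.
\bibitem{GP} V. Gerasimov, L. Potyagailo. Integral criteria of hyperbolicity for graphs and groups. arXiv:2212.13199.
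\bibitem{GS} C. Goodman-Strauss. Matching rules and substitution tilings. \emph{Ann. of Math.} 147 (1998).
\bibitem{Gro} M. Gromov. Asymptotic invariants of infinite groups. \emph{London Math. Soc. Lecture Note Ser.} 182, 1993.
\bibitem{KarT} A. Kar. \emph{Discrete Groups and CAT(0) Asymptotic Cones}. PhD thesis, The Ohio State University, 2008.
\bibitem{Kar} A. Kar. Asymptotically CAT(0) groups. \emph{Publ. Mat.} 55 (2011), 67--91. arXiv:0810.4046.
\bibitem{KP} J. Kari, P. Papasoglu. Deterministic aperiodic tile sets. \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{Mar} B. Martelli. A 4-dimensional pseudo-Anosov homeomorphism. arXiv:2511.10530.
\bibitem{MW} J.P. McCammond, D.T. Wise. Fans and ladders in small cancellation theory. \emph{Proc. London Math. Soc.} 84 (2002).
\bibitem{Moz} S. Mozes. Tilings, substitution systems and dynamical systems generated by them. \emph{J. Analyse Math.} 53 (1989).
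\bibitem{PT} J. Pach, G. Tardos. Cutting a convex body into fat parts and approximating Euclidean distance by graph distances. arXiv:2609.20702.
\bibitem{Pap} P. Papasoglu. Strongly geodesically automatic groups are hyperbolic. \emph{Invent. Math.} 121 (1995).
\bibitem{Rad} C. Radin. The pinwheel tilings of the plane. \emph{Ann. of Math.} 139 (1994).
\bibitem{RS} C. Radin, L. Sadun. The isoperimetric problem for pinwheel tilings. \emph{Comm. Math. Phys.} 177 (1996).
\end{thebibliography}

\end{document}
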